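\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gen}{\mathfrak g}
\newcommand{\fD}{\mathfrak D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
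\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spn}{span}

\title{Explicit Codes approaching Generalized Singleton Bound\\ over Optimal Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit linear codes that achieve list decoding capacity with list size $O(1/\eps)$ over an alphabet of size $2^{O(1/\eps)}$. The list size and the exponent of the alphabet size are both optimal up to constant factors. The smallest alphabet previously known for explicit codes with this list size was $2^{O(1/\eps^4)}$.

Our codes are obtained by twisting an interleaved algebraic-geometry code with a pattern of constant size. The proof shows that a twist which is good on one level of the Garcia--Stichtenoth tower is good on all higher levels. For every $R,\eps\in(0,1)$ and every square prime power $q\ge 2^{C/\eps}$, where $C$ is an absolute constant, this gives explicit linear codes $\cC\subseteq\F_q^n$ of rate at least $R$ with the following properties.
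\begin{itemize}
\item The $\eps$-relaxed generalized Singleton bound holds for all list sizes at once: every $g\in\F_q^n$ and every nonempty $\cH\subseteq\cC$ satisfy
\[
\E_{h\in\cH}[\Delta(g,h)]~\ge~\frac{|\cH|-1}{|\cH|}\cdot(1-R-\eps).
\]
\item A deterministic algorithm list decodes $\cC$ from radius $1-R-\eps$ in time $O_q(n^{O(1)})$.
\end{itemize}
\end{abstract}

\section{Introduction}

A code $\cC\subseteq\Sigma^n$ has rate $R=\frac1n\log_{|\Sigma|}|\cC|$, and we write $\Delta$ for the fractional Hamming distance. The Singleton bound limits unique decoding to a fraction $(1-R)/2$ of errors. A decoder that may return a list can correct a fraction $1-R-\eps$, provided that the list and the alphabet are large enough in terms of $\eps$. This paper gives explicit codes for which both are as small as possible, in order of growth.

\paragraph{List decoding capacity.}
Over an alphabet of size $q$, subexponential lists at radius $\beta$ require $R\le 1-H_q(\beta)$, where $H_q$ is the $q$-ary entropy function. For fixed $R$ and $\beta=1-R-\eps$, this forces $q\ge2^{\Omega(1/\eps)}$. Random codes match this alphabet size with lists of size $O(1/\eps)$.

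The first explicit codes reaching radius $1-R-\eps$ were the folded Reed--Solomon codes of Guruswami and Rudra~\cite{GR08}, whose alphabet grows with $n$. Algebraic-geometry codes brought the alphabet down to $(1/\eps)^{O(1/\eps^2)}$~\cite{GX22}, and Guo and Ron-Zewi~\cite{GRZ22} achieved this explicitly with lists of size $2^{\poly(1/\eps)}$. We know of no earlier explicit construction over an alphabet of size $2^{O(1/\eps)}$, even with lists of polynomial size.

\paragraph{Generalized Singleton bounds.}
Shangguan and Tamo~\cite{ST20} showed that lists of size less than $k$ are possible only up to radius about $\frac{k-1}{k}(1-R)$. In particular, list size $\Omega(1/\eps)$ is needed at capacity. A code meets the \emph{$\eps$-relaxed average-radius} form of their bound if, for every word $g$ and all distinct codewords $h_1,\dots,h_k$,
\begin{equation}\label{eq:gsb}
\sum_{i=1}^k\Delta(g,h_i)~\ge~(k-1)(1-R-\eps).
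\end{equation}
Alrabiah, Guruswami and Li~\cite{AGL24} proved that this requires an alphabet of size $2^{\Omega_{k,R}(1/\eps)}$ for each fixed $k\ge3$.

\paragraph{Explicit codes over constant alphabets.}
Chen and Zhang~\cite{CZ25} established \eqref{eq:gsb} for folded Reed--Solomon codes. Jeronimo, Mittal, Srivastava and Tulsiani~\cite{JMST25} gave the first explicit codes satisfying it over a constant alphabet, of size $2^{(k^k/\eps)^{O(1)}}$, by the expander construction of Alon, Edmonds and Luby (AEL). At capacity their alphabet is doubly exponential in $\poly(1/\eps)$.

Goyal, Guruswami and Hsieh~\cite{GGH26} extended this approach to subspace design codes. Cheng, Wu, Zhang and Zhu~\cite{CWZZ26}, and independently Jeronimo (see the discussion in~\cite{CWZZ26}), then obtained designs for dimension $r$ with $O(r/\eps^3)$ bits per symbol. This gives list size $O(1/\eps)$ over an alphabet of size $2^{O(1/\eps^4)}$. Even designs matching the random benchmark of $O(r/\eps)$ bits would give only $2^{O(1/\eps^2)}$ by this route. In another direction, Xing, Yuan and Zhu~\cite{XYZ26}, building on Alrabiah, Goyal and Guruswami~\cite{AGG26}, constructed one-point algebraic-geometry codes with list size $O(1/\eps)$ over fields of size $2^{O_\eps(1)}$.

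\subsection{Twisted codes and our results}

We call a family of linear codes \emph{explicit} if, for fixed parameters, a generator matrix can be computed deterministically in time polynomial in $n$.

\begin{theorem}[See Corollary~\ref{cor:main}]\label{thm:intro}
There is an absolute constant $C$ such that the following holds. For all $R,\eps\in(0,1)$ and every square prime power $q\ge2^{C/\eps}$, there is an explicit infinite family of linear codes $\cC\subseteq\F_q^n$ of rate at least $R$ such that, for every $g\in\F_q^n$ and every nonempty $\cH\subseteq\cC$,
\[
\sum_{h\in\cH}\Delta(g,h)~\ge~(|\cH|-1)(1-R-\eps).
\]
\end{theorem}

The field does not depend on $|\cH|$. By the lower bounds above, its size is optimal up to the value of $C$, both at capacity and for each fixed $|\cH|\ge3$. Applying the theorem with $\eps/2$ gives the following.

\begin{corollary}
For all $R,\eps\in(0,1)$ there are explicit linear codes of rate at least $R$, over a field of characteristic two and size $2^{O(1/\eps)}$, in which every ball of radius $1-R-\eps$ contains at most $\max\{1,2(1-R)/\eps\}$ codewords.
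\end{corollary}

\paragraph{The construction.}
A message is a vector $v=(v_1,\dots,v_m)$ of functions on a curve with $n$ rational points, each function having at most about $Rn/m$ poles. Its symbol at a point $P$ is the single field element $\ip{\lambda_P}{v(P)}$. The curve covers a fixed \emph{base} curve, and $\lambda_P\in\F_q^m$ depends only on the image of $P$ in the base. The \emph{twist} $\lambda$ is therefore an object of constant size. It plays the part of the inner code in~\cite{JMST25}. Our main technical statement, Theorem~\ref{thm:global}, is a local-to-global result: one good twist works on all the curves of the tower above the base.

\paragraph{Remarks.}
\begin{itemize}
\item[-] The codes are linear over their alphabet, and they satisfy the stronger inequality with erasures that was introduced in~\cite{JMST25}.
\item[-] The twist is found by an exhaustive search whose cost depends only on $q$. This cost, and the smallest block length, are very large.
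\item[-] We do not obtain the LDPC property of the codes in~\cite{JMST25}.
\item[-] We do not determine the best constant $C$. In particular, we do not reach the exact capacity $1-H_q(\beta)$ for a fixed $q$, which remains open for binary codes (see~\cite{KR26}).
\end{itemize}

\paragraph{Algorithms.}
The same codes can be decoded up to capacity, with a running time whose exponent does not depend on $\eps$.

\begin{theorem}[See Theorem~\ref{thm:decode}]
The codes of Theorem~\ref{thm:intro} can be chosen so that a deterministic algorithm finds all codewords within distance $1-R-\eps$ of a given word in time $O_q(n^{O(1)})$. There are $O(1/\eps)$ such codewords.
\end{theorem}

\subsection{An overview of proofs and techniques}

Suppose first that the differences $w_1,\dots,w_r$ of the messages in a list are linearly independent over the function field. At each point, the agreements among the codewords impose linear equations on $w(P)$, from one of $2^{O(r)}$ possible patterns.

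\paragraph{Hidden derivatives.}
We interpolate a polynomial $Q$ in $w$ and its first $d$ derivatives, so that $Q(w)$ vanishes to high order at a point whichever pattern occurs there. This is the hidden-derivative method, introduced for Reed--Solomon codes by Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCP26} and extended by Jeronimo~\cite{Jer26}. The reverse Taylor identity \eqref{eq:taylor} and the weighting of derivatives come from that work, and a similar count appears for jet differentials in complex geometry~\cite{Dem11}. In suitable units, each equation contributes $\ln d$ to the order of vanishing, while allowing for all patterns costs $O(r)$. The relative loss is $O(1/\log d)$. We take $q=\poly(d)$, which explains the alphabet size.

\paragraph{From one equation to a contradiction.}
So far, a bad list only satisfies $Q(w)=0$. To rule it out we need a polynomial $Q$ that does \emph{not} vanish on $w$. Since the patterns do not depend on the received word, we can interpolate on the base curve, where there are only finitely many objects. We choose the twist at random, much as Thommesen~\cite{Tho83} chose inner codes. Its distribution is invariant under matrices of low-degree polynomials, and these can move $w$ to a generic position. A concentration argument shows that a single typical twist inherits this symmetry, at the price of a few exceptional points. Thus one nonzero $Q$ yields enough of them to exclude every $w$. The idea of moving one differential equation to get many is reminiscent of Siu's slanted vector fields~\cite{Siu04}.

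\paragraph{Dependent codewords.}
A code of this kind contains messages that are dependent over the function field. The patterns then involve the coefficients $\phi$ of the dependencies. These have few poles, so we can afford to make them additional variables of $Q$. The symmetry does not move $\phi$, and $Q$ may vanish identically at the true $\phi$. We get around this by passing to a leading Taylor coefficient in $\phi$, which vanishes at the evaluation points to almost the same order as $Q$.

\paragraph{Induction.}
We split the list along a flag of affine subspaces, as in~\cite{CZ25} and, over function fields, in~\cite{XYZ26}. Naming a representative of each part would lose a factor $\log(1/\eps)$ in the exponent of the alphabet. Instead we order the list, join consecutive agreeing codewords, and charge each pair its length. The charges at one coordinate add up to less than the size of the list.

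\paragraph{Outline of the algorithm.}
The decoder interpolates through the received word. We show that the common zeros of its interpolants lie in a space of low dimension over the function field. Such a space is also the first step of the decoders in~\cite{AGG26,XYZ26}, where it is found by other means. A subcode from~\cite{GRZ22} meets this space in a constant number of messages.

\section{Preliminaries}

\subsection{Function fields and derivatives}

Let $q$ be a square prime power. The Garcia--Stichtenoth tower~\cite{GS96} (see also~\cite[Section 7.4]{Sti09}) is an infinite chain of finite separable extensions of $\F_q(x)$, all with constant field $\F_q$. We call them \emph{levels}. There are $q-\sqrt q$ elements $\alpha\in\F_q$ such that the zero of $x-\alpha$ splits completely in every level. The places above these zeros are the \emph{evaluation places}. If a level $K$ has $n$ evaluation places, then
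\begin{itemize}
\item[-] $[K:\F_q(x)]=n/(q-\sqrt q)$, and the pole of $x$ is totally ramified, with a rational place $P_\infty$ above it;
\item[-] the genus of $K$ satisfies $\gen\le n/(\sqrt q-1)$.
\end{itemize}
Let $L(a)$ be the space of functions with pole divisor at most $aP_\infty$, so that $\dim L(a)\ge a+1-\gen$. At an evaluation place $P$ we use the uniformizer $T=x-x(P)$, and we write $v_T$ for the order of vanishing. A basis of $L(a)$, and its expansions at the evaluation places to any given precision, can be computed in time polynomial in $n$, $a$ and the precision~\cite{SAK01}.

The Hasse derivatives $f^{[j]}$ are defined by the $\F_q$-algebra map $f\mapsto\sum_jf^{[j]}\tau^j$ from $K$ to $K[[\tau]]$ with $f^{[0]}=f$ and $x\mapsto x+\tau$. If $f$ is regular at an evaluation place $P$, then so are its derivatives, and setting $\tau=-T$ gives
\begin{equation}\label{eq:taylor}
\sum_{j=0}^d(-T)^jf^{[j]}~\equiv~f(P)\pmod{T^{d+1}}.
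\end{equation}
The following standard estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:poles}
There is an effective divisor $\fD$ of degree at most $8n/(\sqrt q-1)$ such that, for all $a,j\ge0$ and $f\in L(a)$, the pole divisor of $f^{[j]}$ is at most $aP_\infty+j\fD$.
\end{lemma}

\subsection{Twisted codes}

Throughout, $k$ is an integer larger than a suitable absolute constant, and
\[
d=m=\lceil4e^k\rceil,\qquad B=d^4,\qquad D=(k+4)mB,\qquad D'=4(k+3)k^3B,\qquad q\ge d^6.
\]
We use freely that $d$ is larger than any fixed polynomial in $k$.

Fix a level $K_0$, the \emph{base}, with $t$ evaluation places, genus $\gen_0$ and spaces $L_0(a)$. A \emph{twist} $\lambda$ assigns a nonzero vector $\lambda_P\in\F_q^m$ to each evaluation place $P$ of $K_0$. Let $K\supseteq K_0$ be a level with $n$ evaluation places. Each base evaluation place has $n/t$ places above it, and these inherit its vector. Note that $L_0(a)\subseteq L(an/t)$.

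\begin{definition}[Twisted code]
Let $\kappa\ge1$ be an integer with $\rho:=m\kappa/n\le1$. A \emph{message} is a vector $v\in L(\kappa)^m$. Its encoding $c(v)\in\F_q^n$ has the symbol $c(v)_P=\ip{\lambda_P}{v(P)}$ at each evaluation place $P$.
\end{definition}

\subsection{Patterns and good twists}

\paragraph{Shapes and patterns.}
A \emph{shape} is a partition of $\{0,\dots,k'\}$, where $1\le k'<k$, into consecutive nonempty intervals $I_0=\{0\},I_1,\dots,I_r$. A pair $p=(a,b)$ with $a<b$ has length $|p|=b-a$. It is \emph{crossing} if $a$ and $b$ lie in different intervals, and then $j(p)$ denotes the index of the interval containing $b$. A \emph{pattern} $\pi$ is a set of crossing pairs with distinct values of $j(p)$. We put
\[
S(\pi)=\sum_{p\in\pi}(k-|p|),\qquad \mu(\pi)=B\cdot(S(\pi)-r).
\]

\paragraph{Jet variables.}
A \emph{jet variable} $Y$ is a tuple of indeterminates $Y^{(0)},\dots,Y^{(d)}$, where $Y^{(j)}$ has \emph{weight} $j+1$. We write $\widetilde Y=\sum_{j}(-T)^jY^{(j)}$. Substituting a function $f$ for $Y$ means setting $Y^{(j)}=f^{[j]}$. We will also substitute arbitrary values for the indeterminates, and we call this an \emph{assignment}.

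Given a shape, let $W$ be an $m\times r$ matrix of jet variables, with columns $W_1,\dots,W_r$. Let $\Phi$ consist of the jet variables $\Phi_{p,i}$, for crossing pairs $p$ and $1\le i\le j(p)$. There are at most $k^3$ of these. Let $N$ be the total number of indeterminates in $W$ and $\Phi$. The \emph{interpolation space} $V$ is the $\F_q$-span of the monomials that have weight at most $BN$, degree at most $D$ in each column $W_i$, and degree at most $D'$ in $\Phi$.

\paragraph{Local conditions.}
At an evaluation place $P$, define for each crossing pair $p$
\[
G_p=\sum_{i\le j(p)}\ip{\lambda_P}{\widetilde W_i}\cdot\widetilde\Phi_{p,i}.
\]
For a pattern $\pi$, let $\cI_P(\pi)$ be the ideal of $\F_q[[T]][W,\Phi]$ generated by the products
\[
T^i\prod_{p\in\pi}G_p^{u_p}\qquad\text{with}\quad i,u_p\ge0,\quad i+(d+1)\sum_{p\in\pi}u_p\ge\mu(\pi).
\]
A polynomial $Q\in V\otimes L_0(a)$ \emph{passes at $P$} if its expansion at $P$ lies in $\cI_P(\pi)$ for every pattern $\pi$. Otherwise it \emph{fails} at $P$. This depends only on the base place below $P$.

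For an assignment $\phi$ to $\Phi$, introduce new indeterminates $Z$ and expand
\[
Q(W,\phi+Z)=\sum_\beta Q_\beta(W)Z^\beta .
\]
Let $\ord_\phi Q$ be the least total degree $|\beta|$ for which $Q_\beta$ is not the zero polynomial.

\begin{definition}[Good twist]\label{def:good}
A twist is \emph{good} if the following holds for every shape, every field $\Omega\supseteq K_0$, and every assignment $(w,\phi)$ in $\Omega$ for which the matrix $w^{(0)}$ has rank $r$. There are $Q\in V\otimes L_0(5Bt)$, failing at no more than $t/d$ base places, and a multi-index $\beta$, such that
\[
Q_\beta(w)\ne0\qquad\text{and}\qquad(d+1)(|\beta|-\ord_\phi Q)\le B.
\]
\end{definition}

\section{The generalized Singleton bound from a good twist}\label{sec:global}

We allow the received word to contain erasures, written $\bot$. Erased coordinates do not count towards $\Delta$, which is still normalized by $n$.

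\begin{theorem}\label{thm:global}
Let $\lambda$ be a good twist and let $K\supseteq K_0$ be any level. For every $g\in(\F_q\cup\{\bot\})^n$ with a fraction $s$ of erasures, and every nonempty set $\cH$ of at most $k$ messages,
\[
\sum_{v\in\cH}\Delta(g,c(v))~\ge~(|\cH|-1)\Big(1-s-\rho-\frac{13}k\Big).
\]
\end{theorem}

\paragraph{Leading coefficients.}
We first show that the Taylor coefficients of $Q$ of nearly minimal degree inherit its vanishing.

\begin{lemma}\label{lem:leading}
Let $\cO=\F[[T]]$ for a field $\F\supseteq\F_q$, and let $Q\in\cI_P(\pi)$ be nonzero. Let $(w,\phi)$ be an assignment in $\cO$ such that, for every $p\in\pi$, the value $G_p(w,\phi)$ is divisible by $T^{d+1}$ and $\widetilde\phi_{p,j(p)}$ is a unit. Then, for every $\beta$,
\[
v_T(Q_\beta(w))~\ge~\mu(\pi)-(d+1)(|\beta|-\ord_\phi Q).
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(\pi)$ and $o=\ord_\phi Q$. We deform $w$ to an assignment $w(Z)$ in $\cO[[Z]]$ such that $w(0)=w$ and
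\[
G_p(w(Z),\phi+Z)=G_p(w,\phi)\qquad\text{for all }p\in\pi.
\]
To do so, fix a coordinate in which $\lambda_P$ is nonzero, and take the pairs of $\pi$ in increasing order of $j(p)$. For each pair, solve its equation for that coordinate of $W_{j(p)}^{(0)}$. The coefficient of this unknown is a unit of $\cO[[Z]]$, and the earlier equations do not involve it.

Let $U$ be new indeterminates, one for each indeterminate of $W$, and consider
\[
F(U,Z)=Q\big(w(Z)+T^{d+1}U,\ \phi+Z\big)\in\cO[U][[Z]].
\]
At this assignment every $G_p$ with $p\in\pi$ is divisible by $T^{d+1}$, so $F$ is divisible by $T^\mu$. Also, $F$ has no terms of degree less than $o$ in $Z$. Hence $F(U,T^{d+1}Z)$ is divisible by $T^{\mu+(d+1)o}$.

Now substitute $U=(w-w(T^{d+1}Z))/T^{d+1}$, whose entries lie in $\cO[[Z]]$. It follows that $Q(w,\phi+T^{d+1}Z)$ is divisible by $T^{\mu+(d+1)o}$. Its coefficient of $Z^\beta$ is $T^{(d+1)|\beta|}Q_\beta(w)$.
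\end{proof}

\paragraph{Agreements across a flag.}
The next lemma is the only place in this section where the twist is used.

\begin{lemma}\label{lem:flag}
Fix a shape $I_0,\dots,I_r$ and messages $v_0,\dots,v_{k'}$. Suppose that $w_1,\dots,w_r\in L(\kappa)^m$ are linearly independent over $K$, and that
\[
v_a-v_0\in\spn_K(w_1,\dots,w_j)\setminus\spn_K(w_1,\dots,w_{j-1})\qquad\text{for all }j\ge1,\ a\in I_j.
\]
For each evaluation place $P$, let $\pi_P$ be a pattern with $c(v_a)_P=c(v_b)_P$ for all $(a,b)\in\pi_P$. If the twist is good, then $\E_P[S(\pi_P)]\le r(k\rho+12)$.
\end{lemma}

\begin{proof}
Let $\delta$ be a nonzero $r\times r$ minor of $w=(w_1,\dots,w_r)$. By Cramer's rule, every crossing pair $p=(a,b)$ satisfies
\[
\delta\cdot(v_b-v_a)=\sum_{i\le j(p)}\phi_{p,i}\,w_i,\qquad\text{where }\phi_{p,i}\in L(r\kappa)\text{ and }\phi_{p,j(p)}\ne0.
\]
Substitute these functions for $W$ and $\Phi$, and let $Q$ and $\beta$ be given by Definition~\ref{def:good}. Then $f=Q_\beta(w)$ is a nonzero element of $K$. We compare its poles with its zeros.

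By Lemma~\ref{lem:poles}, the number of poles of $f$ is at most
\[
5Bn+rD(\kappa+d\deg\fD)+D'(r\kappa+d\deg\fD)~\le~Bn\big(r(k+4)\rho+5.5\big).
\]
Here the main term is $rD\kappa=r(k+4)\rho Bn$. The terms involving $D'$ or $\fD$ add up to at most $Bn\cdot\poly(k)/d$, because $\kappa\le n/d$ and $\deg\fD\le8n/(d^3-1)$.

Call $P$ \emph{bad} if $Q$ fails at $P$, or if $\phi_{p,j(p)}(P)=0$ for some crossing pair $p$. The fraction of bad places is at most $1/d+k^2r\kappa/n\le(1+k^3)/d$. If $P$ is not bad and $p=(a,b)\in\pi_P$, then \eqref{eq:taylor} shows that $\widetilde\phi_{p,j(p)}$ is a unit and that
\[
G_p(w,\phi)\equiv\delta(P)\big(c(v_b)_P-c(v_a)_P\big)=0\pmod{T^{d+1}}.
\]
By Lemma~\ref{lem:leading}, $f$ vanishes at $P$ to order at least $B(S(\pi_P)-r-1)$. At the bad places $f$ is regular and $S(\pi_P)\le k^2$. So $f$ has at least $Bn(\E_P[S(\pi_P)]-r-1.5)$ zeros. Therefore
\[
\E_P[S(\pi_P)]~\le~r(k+4)\rho+r+7~\le~r(k\rho+12).\qedhere
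\]
\end{proof}

\paragraph{The induction.}
Fix $g$. Given an enumeration $v_0,\dots,v_{k'}$ of $\cH$, let $A_P=\{a:c(v_a)_P=g_P\}$. Let $E_P$ be the set of pairs $(a,b)$ of consecutive elements of $A_P$.

\begin{claim}\label{claim:order}
Every nonempty set $\cH$ of at most $k$ messages has an enumeration for which
\[
\E_P\Big[\sum_{p\in E_P}(k-|p|)\Big]~\le~(|\cH|-1)(k\rho+12).
\]
\end{claim}

\begin{proof}
We use induction on $|\cH|$. There is nothing to prove for a single message. Otherwise, let $y_0,\dots,y_r\in\cH$ be an affine basis of the affine span of $\cH$ over $K$, so that $r\ge1$. Let $\cH_j$ consist of the messages of $\cH$ that lie in the affine span of $y_0,\dots,y_j$ but not in that of $y_0,\dots,y_{j-1}$. The sets $\cH_0=\{y_0\},\cH_1,\dots,\cH_r$ partition $\cH$ into nonempty proper subsets.

Enumerate each $\cH_j$ by induction, and concatenate the enumerations in order. This defines a shape. The non-crossing pairs of $E_P$ are exactly the pairs that arise from the individual sets $\cH_j$, and they have the same lengths. They contribute at most $\sum_j(|\cH_j|-1)(k\rho+12)$.

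A crossing pair of $E_P$ that ends in $I_j$ must end at the first element of $A_P\cap I_j$. So the crossing pairs form a pattern. By Lemma~\ref{lem:flag} with $w_j=y_j-y_0$, they contribute at most $r(k\rho+12)$. Finally, $r+\sum_j(|\cH_j|-1)=|\cH|-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The lengths of the pairs in $E_P$ add up to at most $|\cH|-1$. So Claim~\ref{claim:order} gives
\[
\E_P[|E_P|]~\le~(|\cH|-1)(\rho+13/k).
\]
At a place that is not erased, the number of messages whose encoding disagrees with $g$ is $|\cH|-|A_P|\ge|\cH|-1-|E_P|$. Averaging over $P$ completes the proof.
\end{proof}

Good twists are constructed in Section~\ref{sec:twist}. We now choose the parameters, leaving room for the subcode that the decoder will need.

\begin{corollary}\label{cor:main}
Let $R,\eps\in(0,1)$ with $R+\eps<1$. Let $k\ge17/\eps$, let $\lambda$ be a good twist, let $n\ge km$, and put $\kappa=\lceil(R+2/k)n/m\rceil$. Let $\cM\subseteq L(\kappa)^m$ be any subspace of codimension at most $m(\kappa+1)/k$. Then $\cC=c(\cM)$ has rate at least $R$. For every $g$ with a fraction $s$ of erasures and every nonempty $\cH\subseteq\cC$,
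\[
\sum_{h\in\cH}\Delta(g,h)~\ge~(|\cH|-1)(1-R-s-\eps).
\]
Every ball of radius $1-R-\eps$ in $\F_q^n$ contains fewer than $k$ codewords.
\end{corollary}

\begin{proof}
We have $R+2/k\le\rho\le R+3/k$, so $\rho+13/k<1$. Theorem~\ref{thm:global}, applied to two messages with $g$ the encoding of one of them, shows that $c$ is injective. Moreover,
\[
\dim\cM~\ge~m(\kappa+1-\gen)-\frac{m(\kappa+1)}k~\ge~\Big(\rho-\frac1k\Big)n-\frac{dn}{d^3-1}~\ge~Rn.
\]
For $|\cH|\le k$ the inequality follows from Theorem~\ref{thm:global}. For $|\cH|\ge k$, we average that theorem over the subsets of size $k$, and get
\[
\E_{h\in\cH}[\Delta(g,h)]~\ge~\Big(1-\frac1k\Big)\Big(1-s-\rho-\frac{13}k\Big)~>~1-s-\rho-\frac{14}k~\ge~1-R-s-\eps.
\]
This gives the inequality for large sets, and also the bound on the list size.
\end{proof}

We may take $k=O(1/\eps)$, so the condition $q\ge d^6$ holds once $q\ge2^{C/\eps}$. Together with Theorem~\ref{thm:twist} below, this proves Theorem~\ref{thm:intro}. When $R+\eps\ge1$, the code $\F_q^n$ already has all the required properties.

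\section{Good twists}\label{sec:twist}

\begin{theorem}\label{thm:twist}
Some level $K_0$ has a good twist. Such a level and twist can be found in time depending only on $q$.
\end{theorem}

We first produce one nonzero polynomial that passes everywhere, for an arbitrary twist. We then use a random twist to produce many.

\paragraph{Counting the local conditions.}

\begin{lemma}\label{lem:count}
For every shape and twist, passing at a given base place amounts to at most $4B\dim V$ homogeneous linear conditions over $\F_q$.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_N$ be the weights of the indeterminates. Their sum is at most $(km+k^3)(d+2)^2\le B$. The simplex $\{y\in\mathbb R_{\ge0}^N:\sum_i\omega_iy_i\le BN\}$ has volume
\[
\vol=\frac{(BN)^N}{N!\prod_i\omega_i}.
\]

We first bound $\dim V$ from below. For a uniform point $y$ of the simplex, the coordinates have negative covariances, and $y_i$ has mean at most $B/\omega_i$ and variance at most $(B/\omega_i)^2$. We have $\sum_{j=0}^d1/(j+1)\le k+3$. So the sum of the coordinates belonging to one column of $W$ has mean at most $(k+3)mB$ and variance at most $2mB^2$. By Chebyshev's inequality it exceeds $D$ with probability at most $2/m$. By Markov's inequality, the sum of the coordinates belonging to $\Phi$ exceeds $D'$ with probability at most $1/4$. Thus, with probability at least $1/2$, rounding $y$ down gives the exponent vector of a monomial in $V$. Hence $\dim V\ge\vol/2$.

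Next fix a pattern $\pi$ with $\ell$ pairs and $\mu=\mu(\pi)>0$. Patterns with $\mu\le0$ impose no conditions. We bound the dimension of the image of $V\otimes\F_q[[T]]$ modulo $\cI_P(\pi)$. For each jet variable $Y$, use $\widetilde Y$ as a coordinate in place of $Y^{(0)}$. Then make a linear change in each column so that $X_j=\ip{\lambda_P}{\widetilde W_j}$ is a coordinate. These changes preserve weight if $T$ is given weight $-1$. So every element of $V\otimes\F_q[[T]]$ is a sum of terms of the form $T^i$ times a monomial of weight at most $BN+i$ in the new coordinates.

In these coordinates $G_p$ is homogeneous and does not involve $T$. Take a lexicographic order with $X_r>\dots>X_1$ above all other coordinates. The leading monomial of $G_p$ is $X_{j(p)}\widetilde\Phi_{p,j(p)}$, and for $p\in\pi$ these monomials are pairwise coprime. Call a monomial \emph{standard} if none of them divides it. By repeated division, the image is spanned by the elements
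\[
T^i\prod_{p\in\pi}G_p^{u_p}\cdot\mathfrak m,\qquad i+(d+1)|u|<\mu,\quad\mathfrak m\text{ standard of weight at most }BN+i.
\]

A standard monomial omits one of two coordinates of weight one for each $p\in\pi$. Comparing lattice points with volume, the number of choices of $\mathfrak m$ is at most
\[
2^\ell\,\frac{(BN+i+B)^{N-\ell}}{(N-\ell)!\prod_j\omega_j}~\le~\vol\cdot\Big(\frac2B\Big)^\ell e^{1+i/B}.
\]
Also,
\[
\sum_{u,i}e^{i/B}~\le~Be^{\mu/B}\sum_ue^{-(d+1)|u|/B}~=~\frac{Be^{\mu/B}}{(1-e^{-(d+1)/B})^\ell}~\le~Be^{\mu/B}\Big(\frac{2B}d\Big)^\ell.
\]
Since $4/d\le e^{-k}$, the pattern $\pi$ imposes at most
\[
eB\vol\cdot(4/d)^\ell e^{S(\pi)-r}~\le~eB\vol\cdot e^{-r}\prod_{p\in\pi}e^{-|p|}
\]
conditions.

A crossing pair with $j(p)=j$ straddles the left end of $I_j$, so at most $b$ such pairs have length $b$. Since $\sum_{b\ge1}be^{-b}<1$, we get $\sum_\pi\prod_{p\in\pi}e^{-|p|}\le2^r$. The total number of conditions is at most $eB\vol\cdot(2/e)^r\le2B\vol\le4B\dim V$.
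\end{proof}

For $0\le i\le d^2$, define
\[
a_i=4Bt+\gen_0+i\cdot\frac{3dkD\,t}{q-\sqrt q},\qquad
\cS_i=\{Q\in V\otimes L_0(a_i):Q\text{ fails at no more than }2i\,t^{5/6}\text{ base places}\}.
\]
These sets are nested, and $a_i\le5Bt$ because $q\ge d^6$. Since $\dim L_0(a_0)>4Bt$, Lemma~\ref{lem:count} shows that $\cS_0$ contains a nonzero polynomial.

\paragraph{Symmetries.}
Split the $m$ rows into a top block of $r$ rows and a bottom block of $m-r$ rows. Let $\Gamma$ be the finite set of matrices
\[
\gamma=\begin{pmatrix}I&0\\A_3&I\end{pmatrix}\begin{pmatrix}I&A_2\\0&I\end{pmatrix}\begin{pmatrix}I&0\\A_1&I\end{pmatrix},
\]
where the entries of $A_1,A_2,A_3$ are polynomials in $\F_q[x]$ of degree at most $d$. These matrices act on $W$ by the Leibniz rule, $(\gamma W)^{(j)}=\sum_{i\le j}\gamma^{[i]}W^{(j-i)}$. Put $Q^\gamma(W,\Phi)=Q(\gamma W,\Phi)$. Let $\gamma^{\mathsf T}\lambda$ be the twist $P\mapsto\gamma(P)^{\mathsf T}\lambda_P$. Since $\det\gamma=1$, the map $\lambda\mapsto\gamma^{\mathsf T}\lambda$ permutes the twists.

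\begin{claim}\label{claim:equivariant}
If $Q\in V\otimes L_0(a_i)$ with $i<d^2$, then $Q^\gamma\in V\otimes L_0(a_{i+1})$. If $Q$ passes at $P$ for $\lambda$, then $Q^\gamma$ passes at $P$ for $\gamma^{\mathsf T}\lambda$.
\end{claim}

\begin{proof}
The substitution preserves the degree in each column and does not increase weight. It multiplies coefficients by polynomials in $x$ of degree at most $3d\cdot kD$, and $x$ has $t/(q-\sqrt q)$ poles on $K_0$. This proves the first statement.

By \eqref{eq:taylor}, $\widetilde{\gamma W}\equiv\gamma(P)\widetilde W\pmod{T^{d+1}}$. So, modulo $T^{d+1}$, the substitution takes the form $G_p$ for $\lambda$ to the form $G_p$ for $\gamma^{\mathsf T}\lambda$. The ideals $\cI_P(\pi)$ depend on these forms only modulo $T^{d+1}$.
\end{proof}

\begin{claim}\label{claim:dense}
Let $w$ be an assignment to $W$ in a field $\Omega\supseteq K_0$, with $w^{(0)}$ of rank $r$. Let $F\in\Omega[W]$ be nonzero of degree at most $kD$. Then $F(\gamma w)\ne0$ for some $\gamma\in\Gamma$.
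\end{claim}

\begin{proof}
View assignments as matrices over $\Omega[\tau]/(\tau^{d+1})$. Then $\gamma$ acts as multiplication by $\gamma(x+\tau)$. For the moment, let the coefficients of the entries of $A_1,A_2,A_3$ range over $\Omega$. The matrices $A_i(x+\tau)$ are then arbitrary matrices over this ring.

Since $w^{(0)}$ has rank $r$ and $m-r\ge r$, we can choose $A_1$ so that the bottom block has rank $r$ modulo $\tau$. The bottom block then has a left inverse, so $A_2$ can make the top block equal to any given invertible matrix. After that, $A_3$ can make the bottom block arbitrary. Thus we reach every matrix with an invertible top block, and these are Zariski dense.

It follows that $F(\gamma w)$ is a nonzero polynomial in the coefficients. Its degree is at most $3kD<q$, so it is nonzero for some choice of coefficients in $\F_q$.
\end{proof}

\paragraph{Random twists.}
The distribution of a uniformly random twist is invariant under $\Gamma$. We now show that a single typical twist has a form of this symmetry.

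\begin{lemma}\label{lem:closure}
If $t$ is large enough in terms of $q$, then there is a twist such that, for every shape,
\begin{equation}\label{eq:closure}
Q^\gamma\in\spn_{K_0}\cS_{i+1}\qquad\text{for all }0\le i<d^2,\ Q\in\cS_i,\ \gamma\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu=\lfloor\sqrt t\rfloor$. By the Hasse--Weil bound, for large $t$ the number of places of $K_0$ of degree $\nu$ lies between $q^\nu/(2\nu)$ and $2q^\nu$. Let $P^*$ be such a place, and let $Q^*\in V\otimes\F_{q^\nu}$, where $\F_{q^\nu}$ is identified with the residue field of $P^*$.

Define $f_i(\lambda;P^*,Q^*)$ to be the least number of base places at which $Q$ fails, among all $Q\in V\otimes L_0(a_i)$ whose reduction at $P^*$ is $Q^*$. Such $Q$ exist by Riemann--Roch, since $a_i\ge2\gen_0+\nu$. Changing one vector $\lambda_P$ changes $f_i$ by at most one. So for a uniformly random twist, McDiarmid's inequality gives
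\[
\Pr\big[\,|f_i-\E f_i|>t^{5/6}\,\big]\le2\exp(-2t^{2/3}).
\]
There are only $\exp(O_q(\sqrt t))$ choices of the shape, $i$, $P^*$ and $Q^*$. Hence we can fix a twist $\lambda$ for which none of these deviations occurs.

Let $Q\in\cS_i$ and $\gamma\in\Gamma$. The reduction $Q^\gamma(P^*)$ depends only on $Q(P^*)$ and $\gamma$. So Claim~\ref{claim:equivariant} and the invariance of the uniform distribution give
\[
\E f_{i+1}(\,\cdot\,;P^*,Q^\gamma(P^*))~\le~\E f_i(\,\cdot\,;P^*,Q(P^*)).
\]
For our twist, it follows that $f_{i+1}(\lambda;P^*,Q^\gamma(P^*))\le2(i+1)t^{5/6}$. In other words, for \emph{every} place $P^*$ of degree $\nu$, some $Q'\in\cS_{i+1}$ has the same reduction at $P^*$ as $Q^\gamma$.

Let $Q_1,\dots,Q_u\in\cS_{i+1}$ be a basis of $\spn_{K_0}\cS_{i+1}$, and suppose that $Q^\gamma$ is not in this span. Then the coefficient matrix of $Q_1,\dots,Q_u,Q^\gamma$ has a nonzero minor of order $u+1$. This minor has at most $5Bt\dim V$ zeros, so for large $t$ it does not vanish at some $P^*$ of degree $\nu$. Replacing $Q^\gamma$ by the corresponding $Q'$ does not change the value of the minor at $P^*$. So $Q'\in\cS_{i+1}$ is independent of $Q_1,\dots,Q_u$, a contradiction.
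\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Search through the levels and their twists until \eqref{eq:closure} holds for every shape and $2d^2t^{5/6}\le t/d$. Each test is a finite computation, and Lemma~\ref{lem:closure} shows that the search ends. We show that the twist found is good.

Fix a shape and an assignment $(w,\phi)$ as in Definition~\ref{def:good}. Let $o_i$ be the least value of $\ord_\phi Q$ over nonzero $Q\in\cS_i$. Then $D'\ge o_0\ge o_1\ge\dots\ge o_{d^2}\ge0$. So for some $i<d^2$,
\[
o_i-o_{i+1}~\le~D'/d^2~\le~B/(d+1).
\]
Choose $Q\in\cS_i$ and $\beta$ with $|\beta|=o_i$ and $Q_\beta\ne0$. By Claim~\ref{claim:dense}, some $\gamma\in\Gamma$ has $(Q^\gamma)_\beta(w)=Q_\beta(\gamma w)\ne0$. The map $Q'\mapsto Q'_\beta(w)$ is $K_0$-linear, so \eqref{eq:closure} gives $Q'\in\cS_{i+1}$ with $Q'_\beta(w)\ne0$. Since $\ord_\phi Q'\ge o_{i+1}$, the pair $(Q',\beta)$ meets all the requirements of Definition~\ref{def:good}.
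\end{proof}

\section{Decoding up to capacity}

\subsection{Additional preliminaries: evasive subspaces}

Identify $\F_q^{bm}$ with $(\F_q[T]/(T^b))^m$. A \emph{block-triangular-Toeplitz (BTT) subspace of rank $r$} is the image of an $m\times r$ matrix over $\F_q[T]/(T^b)$ that has rank $r$ modulo $T$.

\begin{theorem}[Guo and Ron-Zewi~\cite{GRZ22}]\label{thm:btt}
There is an absolute constant $c_0$ such that the following holds whenever $\eta>0$, $r<\eta m/24$ and $q\ge m^{c_0}$. For every $b$, one can find in time $\poly(q,b,m)$ a subspace of $\F_q^{bm}$ of codimension at most $\eta bm$ that meets every BTT subspace of rank $r$ in dimension at most $\poly(r/\eta)$.
\end{theorem}

From now on we also assume $q\ge d^{c_0}$, which only affects the constant $C$. Fix an evaluation place $P_1$. Expansion at $P_1$ modulo $T^{\kappa+1}$ is injective on $L(\kappa)^m$. Let $\cM$ be the preimage under this map of the subspace of Theorem~\ref{thm:btt}, with $b=\kappa+1$, $r=k$ and $\eta=1/k$. Its codimension is at most $m(\kappa+1)/k$, so Corollary~\ref{cor:main} applies to it.

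A $K$-subspace of $K^m$ of dimension at most $k$ lies in a $k$-dimensional subspace of $\F_q((T))^m$. The integral vectors of the latter form a direct summand of $\F_q[[T]]^m$, so they reduce to a BTT subspace of rank $k$. Hence
\begin{equation}\label{eq:evasive}
\dim_{\F_q}(\cM\cap U)\le\poly(k)\qquad\text{for every $K$-subspace $U\subseteq K^m$ with }\dim_KU\le k.
\end{equation}

\begin{theorem}\label{thm:decode}
With this choice of $\cM$, the code of Corollary~\ref{cor:main} can be list decoded from radius $1-R-\eps$ deterministically in time $O_q(n^{O(1)})$.
\end{theorem}

\subsection{The interpolants confine the list to low rank}

Fix a received word $g\in\F_q^n$. Let $Y$ be a column of $m$ jet variables, and let $V_1$ be the space of polynomials over $\F_q$ of degree at most $D$ in $Y$. At an evaluation place $P$, let $\Theta$ be a new indeterminate and solve the equation
\[
\ip{\lambda_P}{\widetilde Y}=g_P+T^{d+1}\Theta
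\]
for one coordinate of $Y^{(0)}$. Let $\iota_P$ denote substitution of this solution. It is an injective $\F_q[[T]]$-linear map on $V_1\otimes\F_q[[T]]$.

On the curve of $K$, let $\cE$ be the subsheaf of $V_1\otimes\cO(5BnP_\infty)$ defined by requiring $T^{Bk}\mid\iota_P(Q)$ at every evaluation place $P$. It is a vector bundle. Its global sections $H^0(\cE)\subseteq V_1\otimes L(5Bn)$ are the decoder's interpolants. Let $\cZ$ be the set of their common zeros over the algebraic closure $\overline K$.

\begin{claim}\label{claim:sound}
If $\Delta(g,c(v))\le1-R-\eps$, then $(v^{[0]},\dots,v^{[d]})\in\cZ$.
\end{claim}

\begin{proof}
Let $Q\in H^0(\cE)$. By \eqref{eq:taylor}, the function $Q(v)$ vanishes to order at least $Bk$ wherever $c(v)$ agrees with $g$. There are at least $(\rho+14/k)n$ such places. On the other hand, $Q(v)$ has at most $5Bn+D(\kappa+d\deg\fD)\le Bn(k\rho+10)$ poles. So $Q(v)=0$.
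\end{proof}

Points of $\cZ$ need not come from messages, so Theorem~\ref{thm:global} says nothing about them. However, the polynomials supplied by the good twist do apply to them.

\begin{lemma}\label{lem:rank}
The vectors $\xi^{(0)}$ with $\xi\in\cZ$ span a subspace of $\overline K^m$ of dimension less than $k-1$.
\end{lemma}

\begin{proof}
Let $r=k-1$. Suppose that $w=(\xi_1,\dots,\xi_r)$ has columns in $\cZ$ and that $w^{(0)}$ has rank $r$. Take the shape with $I_j=\{j\}$ for $0\le j\le r$. For $p=(a,b)$, let $\phi_{p,i}$ be the constant function $\mathbf 1[i=b]-\mathbf 1[i=a]$. Then $G_p(W,\phi)=\ip{\lambda_P}{\widetilde W_b-\widetilde W_a}$ whenever $a\ge1$. Since $\phi$ is constant, Definition~\ref{def:good} gives $Q$ and $\beta$ with
\[
F:=Q_\beta\in V_1^{\otimes r}\otimes L(5Bn)\qquad\text{and}\qquad F(\xi_1,\dots,\xi_r)\ne0.
\]

We first compare $F$ with $\cE^{\otimes r}$ at a place $P$ where $Q$ passes. Let $A\subseteq\{1,\dots,r\}$. Apply independent copies of $\iota_P$ to the columns in $A$, and leave the other columns as indeterminates. The pairs of consecutive elements of $A$ form a pattern $\pi$ with $S(\pi)\ge k(|A|-1)-r$. We apply Lemma~\ref{lem:leading}, taking $\F$ to be the field generated by all the indeterminates. It shows that, after this substitution,
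\begin{equation}\label{eq:subsets}
v_T(F)~\ge~\mu(\pi)-B~\ge~Bk(|A|-3).
\end{equation}

By the Smith normal form, $V_1\otimes\F_q[[T]]$ has a basis $(e_i)$ with $\iota_P(e_i)=T^{n_i}f_i$, where the $f_i$ are independent modulo $T$. The elements $T^{\max(Bk-n_i,0)}e_i$ then form a basis of $\cE$ at $P$. Write $F=\sum_{\mathbf i}y_{\mathbf i}\,e_{i_1}\otimes\dots\otimes e_{i_r}$. Products in disjoint sets of variables remain independent modulo $T$. So \eqref{eq:subsets} says that
\[
v_T(y_{\mathbf i})+\sum_{a\in A}n_{i_a}~\ge~Bk(|A|-3)\qquad\text{for all $\mathbf i$ and $A$}.
\]
Taking $A=\{a:n_{i_a}<Bk\}$ shows that $T^{3Bk}F$ lies in $\cE^{\otimes r}$ at $P$.

At the at most $n/d$ places where $Q$ fails, $T^{rBk}F$ lies in $\cE^{\otimes r}$ trivially. At $P_\infty$, the bundle $\cE^{\otimes r}$ allows a pole of order $5Bnr$, while $F$ has a pole of order at most $5Bn$. Therefore $F$ is a global section of $\cE^{\otimes r}(\mathfrak A)$ for a divisor $\mathfrak A$ with
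\[
\deg\mathfrak A~\le~3Bkn+rBkn/d-5Bn(r-1)~\le~-Bkn.
\]

Let $\cE^+$ be the part of the Harder--Narasimhan filtration of $\cE$ with slopes greater than $2\gen-1$, and let $\cN=\cE/\cE^+$. If all slopes of a bundle exceed $2\gen-1$, then its twist by $-P_\infty$ has $H^1=0$ by Serre duality. Its global sections therefore span its fiber at $P_\infty$, and hence its generic fiber. We use this twice.

Applied to $\cE^+$, it shows that evaluation at each $\xi_a$ vanishes on the generic fiber of $\cE^+$. So evaluation at $(\xi_1,\dots,\xi_r)$ factors through the generic fiber of $\cN^{\otimes r}$.

Applied to $\cN^\vee(4\gen P_\infty)$, it shows that $\cN$ embeds in a direct sum of copies of $\cO(4\gen P_\infty)$. Hence $\cN^{\otimes r}(\mathfrak A)$ embeds in a direct sum of line bundles of degree $4\gen r+\deg\mathfrak A<0$, and has no nonzero global section. Thus $F$ maps to zero in $\cN^{\otimes r}(\mathfrak A)$. This gives $F(\xi_1,\dots,\xi_r)=0$, a contradiction.
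\end{proof}

\subsection{The algorithm}

By the effective Nullstellensatz~\cite{Kol88}, there are a power $q'$ of $q$ and an integer $D''$, depending only on $q$, with the following property. Let $Q_1,\dots,Q_u\in V_1\otimes K$. If a linear form $z$ over $\overline K$ vanishes on all their common zeros, then $z^{q'}=\sum_jH_jQ_j$ for polynomials $H_j$ over $\overline K$ of degree at most $D''$. The decoder works as follows.

\begin{enumerate}
\item Compute $H^0(\cE)$ by linear algebra over $\F_q$. Select from it a basis $Q_1,\dots,Q_u$ of its $K$-span.
\item By linear algebra over $K$, compute the space $\cA$ of all $y\in K^m$ such that $\sum_iy_i(Y_i^{(0)})^{q'}=\sum_jH_jQ_j$ for some $H_j$ of degree at most $D''$.
\item Compute the $\F_q$-subspace $\cM_g=\{v\in\cM:\sum_iy_iv_i^{q'}=0\text{ for all }y\in\cA\}$.
\item Output every $c(v)$ with $v\in\cM_g$ and $\Delta(g,c(v))\le1-R-\eps$.
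\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
By Claim~\ref{claim:sound}, $\cM_g$ contains every message whose encoding is close to $g$. So the output is correct.

By Lemma~\ref{lem:rank}, the linear forms in $Y^{(0)}$ that vanish on $\cZ$ form a space of dimension more than $m-k$. The coefficient vectors of their $q'$-th powers form a space of the same dimension, which lies in $\cA\otimes_K\overline K$. Hence $\dim_K\cA>m-k$, and the vectors $(v_i^{q'})_i$ with $v\in\cM_g$ have rank less than $k$ over $K$. Raising the entries of a matrix to the power $q'$ does not change its rank. So $\cM_g$ lies in a $K$-subspace of dimension less than $k$, and \eqref{eq:evasive} gives $|\cM_g|\le q^{\poly(k)}$.

The linear systems over $\F_q$ have size $O_q(n)$. Those over $K$ have size $O_q(1)$, and we solve them by Cramer's rule with denominators cleared. Every function that occurs then lies in $L(O_q(n))$, and is represented faithfully by $O_q(n)$ coefficients of its expansion at $P_1$. The total time is $O_q(n^{O(1)})$.
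\end{proof}

\begin{thebibliography}{CWZZ26}\small

\bibitem[AGG26]{AGG26} Alrabiah, Goyal and Guruswami. Preprint on explicit Reed--Solomon codes achieving list decoding capacity, 2026. Cited as described in~\cite{XYZ26}.

\bibitem[AGL24]{AGL24} O. Alrabiah, V. Guruswami and R. Li. AG codes have no list-decoding friends: approaching the generalized Singleton bound requires exponential alphabets. \emph{SODA}, 2024.

\bibitem[BCP$^+$26]{BCP26} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005.

\bibitem[CWZZ26]{CWZZ26} K. Cheng, R. Wu, Z. Zhang and J. Zhu. Alphabet-efficient subspace design codes via dimension-free adaptive sampling. arXiv:2612.28872.

\bibitem[CZ25]{CZ25} Y. Chen and Z. Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. \emph{STOC}, 2025.

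\bibitem[Dem11]{Dem11} J.-P. Demailly. Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture. \emph{Pure Appl. Math. Q.} 7, 2011.

\bibitem[GGH26]{GGH26} R. Goyal, V. Guruswami and J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218.

\bibitem[GR08]{GR08} V. Guruswami and A. Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inform. Theory} 54, 2008.

\bibitem[GRZ22]{GRZ22} Z. Guo and N. Ron-Zewi. Efficient list-decoding with constant alphabet and list sizes. \emph{IEEE Trans. Inform. Theory} 68, 2022. arXiv:2011.05884.

\bibitem[GS96]{GS96} A. Garcia and H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory} 61, 1996.

\bibitem[GX22]{GX22} V. Guruswami and C. Xing. Optimal rate list decoding over bounded alphabets using algebraic-geometric codes. \emph{J. ACM} 69, 2022.

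\bibitem[Jer26]{Jer26} F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870.

\bibitem[JMST25]{JMST25} F. G. Jeronimo, T. Mittal, S. Srivastava and M. Tulsiani. Explicit codes approaching generalized Singleton bound using expanders. \emph{STOC}, 2025. arXiv:2502.07308.

\bibitem[Kol88]{Kol88} J. Koll\'ar. Sharp effective Nullstellensatz. \emph{J. Amer. Math. Soc.} 1, 1988.

\bibitem[KR26]{KR26} M. Kumar and N. Ron-Zewi. Advances in list decoding of polynomial codes. arXiv:2603.03841.

\bibitem[SAK$^+$01]{SAK01} K. W. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth and V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. \emph{IEEE Trans. Inform. Theory} 47, 2001.

\bibitem[Siu04]{Siu04} Y.-T. Siu. Hyperbolicity in complex geometry. In \emph{The Legacy of Niels Henrik Abel}, Springer, 2004.

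\bibitem[ST20]{ST20} C. Shangguan and I. Tamo. Combinatorial list-decoding of Reed--Solomon codes beyond the Johnson radius. \emph{STOC}, 2020.

\bibitem[Sti09]{Sti09} H. Stichtenoth. \emph{Algebraic Function Fields and Codes}, second edition. Springer, 2009.

\bibitem[Tho83]{Tho83} C. Thommesen. The existence of binary linear concatenated codes with Reed--Solomon outer codes which asymptotically meet the Gilbert--Varshamov bound. \emph{IEEE Trans. Inform. Theory} 29, 1983.

\bibitem[XYZ26]{XYZ26} C. Xing, C. Yuan and R. Zhu. Explicit one-point algebraic geometry codes achieving list decoding capacity. arXiv:2612.40389.

\end{thebibliography}

\appendix
\section{Poles of Hasse derivatives}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:poles}]
Let $\fD=2\,\mathrm{Diff}(K/\F_q(x))+P_\infty$. By the Hurwitz formula, the different has degree $2\gen-2+2n/(q-\sqrt q)$. This gives the bound on $\deg\fD$.

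Fix a place $P$ with local ring $\cO_P$ and uniformizer $z$. Let $y=x$ if $P\ne P_\infty$, and let $y=1/x$ otherwise. The valuation of $y'=dy/dz$ at $P$ is the different exponent. The map $x\mapsto x+\tau$ sends $y$ to $y+\tau_1$ with $\tau_1\in\tau\cO_P[[\tau]]$. It sends $z$ to $z+\sigma$, where
\[
y'\sigma+y_2\sigma^2+y_3\sigma^3+\dots=\tau_1
\]
and the $y_i\in\cO_P$ are the Hasse derivatives of $y$ with respect to $z$. Writing $\sigma=y'\sigma_1$ turns this into
\[
\sigma_1+y_2\sigma_1^2+y'y_3\sigma_1^3+\dots=\tau_1/y'^2.
\]
The left side can be inverted over $\cO_P$. So $\sigma$ is a power series in $\tau/y'^2$ with coefficients in $\cO_P$ and no constant term.

Hasse derivatives with respect to $z$ preserve $\cO_P$. Hence the image of any $f\in\cO_P$ lies in $\cO_P[[\tau/y'^2]]$, and $f^{[j]}$ has a pole of order at most $2j\,v_P(y')$. At $P_\infty$, write $f=z^{-a}f_0$ with $f_0\in\cO_P$. The image of $z^{-a}$ is $z^{-a}(1+\sigma/z)^{-a}$, which lies in $z^{-a}\cO_P[[\tau/(zy'^2)]]$. So $f^{[j]}$ has a pole of order at most $a+j(2v_P(y')+1)$ there.
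\end{proof}

\end{document}
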